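\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,tikz-cd}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
\newtheorem{maintechnical}[equation]{Main Technical Theorem}
\newtheorem{addendum}[equation]{Addendum}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\THH}{\mathbf{THH}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{\Lambda}}
\newcommand{\Wh}{\mathit{Wh}}
\newcommand{\SubG}{\mathrm{Sub}\,G(\mathcal{F}\mathit{in})}
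\newcommand{\TO}{\longrightarrow}
\newcommand{\assA}{\textup{[A]}}
\newcommand{\assAo}{\textup{[A$^{\circ}$]}}
\newcommand{\assB}{\textup{[B]}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\title[$K$-theory of group rings and $p$-adic cohomology classes]
{Algebraic $K$-theory of group rings,\\ $p$-adic cohomology classes, and the Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every group $G$, the colimit of the Whitehead groups of the finite subgroups of $G$ injects rationally into the Whitehead group of $G$, and that the same holds for $K_{-1}$.
Both statements come from a constraint, valid for all groups, on the kernel of the rationalized Farrell-Jones assembly map for $\Z[G]$.
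It strengthens the injectivity theorem of L\"uck, Reich, Rognes, and Varisco in three ways.
The whole non-connective assembly map is covered, the homology of the centralizers may have infinite rank and arbitrary torsion, and the number theoretic hypothesis is needed only for representations that occur in this homology.
For Thompson's group $V$ we obtain rational injectivity in all degrees unconditionally.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{INTRO}

For a finite group $H$, the ranks of the Whitehead group $\Wh(H)$ and of $K_{-1}(\Z[H])$ can be read off from representation theory, and they are often positive.
If $H$ lies in an infinite group $G$, one wants to know which of these classes survive in the $K$-theory of $\Z[G]$.
Some relations are forced by inclusion and conjugation.
They are recorded by the category $\SubG$ of finite subgroups of $G$, whose morphisms are the homomorphisms given by conjugation in $G$, taken modulo inner automorphisms of the target.
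Our first result says that rationally there are no other relations.
We write $A_\Q=A\otimes_\Z\Q$.

\begin{theorem}\label{Whitehead}
For every group $G$, the maps
\[
\colim_{H\in\SubG}\Wh(H)_\Q\TO\Wh(G)_\Q
\]
and
\[
\colim_{H\in\SubG}K_{-1}(\Z[H])_\Q\TO K_{-1}(\Z[G])_\Q
\]
are injective.
\end{theorem}

The first statement is posed as a conjecture by Reich and Varisco \cite[Section~2.2]{RV}.
L\"uck, Reich, Rognes, and Varisco proved it when the centralizer of every finite cyclic subgroup has finitely generated first and second homology \cite[Theorem~1.1]{LRRV}.
Their results do not cover the second map.

Theorem~\ref{Whitehead} is a special case of a result about the Farrell-Jones assembly map, whose rational form we now recall.
We write $H_s(\Gamma)=H_s(B\Gamma;\Z)$.
A finite cyclic subgroup $C\le G$ has a centralizer $Z_GC$ and a Weyl group $W_GC=N_GC/Z_GC\le\Aut(C)$.
Let $\Theta_C$ be the idempotent of the rational Burnside ring of $C$ that belongs to the subgroup $C$ itself, and put
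\[
\Theta K_t(C)=\Theta_C\bigl(K_t(\Z[C])_\Q\bigr),
\qquad
E_{s,t}(C)=\bigl(H_s(Z_GC)_\Q\otimes_\Q\Theta K_t(C)\bigr)^{W_GC}.
\]
By work of L\"uck \cite{L-Chern} and Grunewald \cite{Grunewald}, the rationalized Farrell-Jones assembly map for the non-connective $K$-theory of $\Z[G]$ is identified in degree $n$ with a map
\begin{equation}\label{eq:mu}
\mu_n\colon\bigoplus_{(C)}\ \bigoplus_{\substack{s+t=n\\ s\ge0,\ t\ge-1}}E_{s,t}(C)\TO K_n(\Z[G])_\Q\,;
\end{equation}
see \cite[Section~1]{LRRV}.
Here $C$ runs through a fixed set of representatives of the conjugacy classes of finite cyclic subgroups, and we have identified coinvariants of $W_GC$ with invariants.
The summands with $C=1$ form the rationalized classical assembly map.
The Farrell-Jones Conjecture contains the following statement.

\begin{conjecture}\label{conj}
The map $\mu_n$ is injective for every group $G$ and every $n\in\Z$.
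\end{conjecture}

The strongest result we know that uses no geometric information about $G$ is the following.
It extends the theorem of B\"okstedt, Hsiang, and Madsen \cite[Theorem~9.13]{BHM} about the classical assembly map.
We write $K_t(R;\Z_p)$ for the homotopy groups of the $p$-completed $K$-theory spectrum, and $\zeta_c$ for a primitive $c$-th root of unity.

\begin{theorem}[{\cite[Main Theorem~1.13]{LRRV}}]\label{LRRV}
Suppose that the following hold for all finite cyclic subgroups $C\le G$, where $c=|C|$.
\begin{itemize}[leftmargin=3em]
\item[\assA] The groups $H_s(Z_GC)$ are finitely generated for all $s$.
\item[\assB] For all $t\ge0$, the map $K_t(\Z[\zeta_c])\to\prod_pK_t(\Z_p\otimes\Z[\zeta_c];\Z_p)$ becomes injective after tensoring with $\Q$.
\end{itemize}
Then $\mu_n$ is injective on the sum of the summands with $t\ge0$.
\end{theorem}

Assumption \assB{} follows from a conjecture of Schneider and is expected to hold always.
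We remove the restriction $t\ge0$ and weaken \assA.

\begin{maintheorem}\label{main}
Suppose that the following holds for all finite cyclic subgroups $C\le G$.
\begin{itemize}[leftmargin=3em]
\item[\assAo] For all $s$, every subgroup of finite rank of $H_s(Z_GC)/\tors$ is finitely generated.
\end{itemize}
Then $\mu_n$ is injective for all $n\le2$.
If \assB{} holds as well, then $\mu_n$ is injective for all $n\in\Z$.
\end{maintheorem}

For countable $G$, Assumption \assAo{} says that the groups $H_s(Z_GC)/\tors$ are free abelian, of any rank.
The summands with $t=-1$ are new even under \assA.
For example, $\mu_{-1}$, $\mu_0$, $\mu_1$, and $\mu_2$ are injective for outer automorphism groups of free groups and for Thompson's group $T$, both of which satisfy \assA{} \cite[Section~2]{LRRV}.

Number theory can be avoided altogether if the Weyl groups are large.

\begin{theorem}\label{V}
Assume \assAo, and assume for all finite cyclic subgroups $C\le G$ that $W_GC=\Aut(C)$ and that this group acts trivially on $H_*(Z_GC)_\Q$.
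Then $\mu_n$ is injective for all $n\in\Z$.
This applies to Thompson's group $V$.
In particular, $K_{-1}(\Z[V])$ and $K_{4k+1}(\Z[V])$, $k\ge1$, have infinite rank.
\end{theorem}

For the classical assembly map, one prime is enough.

\begin{theorem}\label{classical}
Suppose that for each $s$ there is a regular prime $p$, for example $p=2$, such that $H_s(G)/\tors$ has no subgroup isomorphic to $\Z[\frac1p]$.
Then the classical assembly map $BG_+\wedge\K(\Z)\to\K(\Z[G])$ is rationally injective in all degrees.
\end{theorem}

All these results follow from one statement that makes no assumption on $G$.
It needs two definitions.
An abelian group $H$ is \emph{$p$-separable} if every non-zero element of $H\otimes_\Z\Q_p$ is detected by the $\Q_p$-linear extension of some homomorphism $H\to\Z_p$.
Next, let $\mathcal M_C\cong\prod_{d\mid c}\Z[\zeta_d]$ be the maximal order of $\Q[C]$.
For $t\ge1$ let
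\[
\lambda_p\colon K_t(\Z[C])_\Q\TO K_t(\Z_p\otimes\mathcal M_C;\Z_p)_\Q
\]
be the natural map, whose target is a $\Q_p$-vector space.
For $\varphi\in\Hom(H_s(Z_GC),\Z_p)$ we write $\varphi\otimes\lambda_p$ for the map $z\otimes x\mapsto\varphi(z)\lambda_p(x)$, and we define
\[
N_{s,t}(C)=\bigl\{\,y\in E_{s,t}(C)\bigm|(\varphi\otimes\lambda_p)(y)=0\text{ for all primes $p$ and all $\varphi$}\,\bigr\}.
\]

\begin{maintechnical}\label{technical}
Let $G$ be any group, let $n\in\Z$, and let $y=(y_{s,t}(C))$ be an element of the kernel of $\mu_n$.
\begin{enumerate}
\item\label{i:zero} All components of $y$ with $t=0$ vanish.
\item\label{i:positive} If $t\ge1$, then $y_{s,t}(C)\in N_{s,t}(C)$.
\item\label{i:negative} Suppose that all components of $y$ with $t\ge1$ vanish.
Then $y_{n+1,-1}(C)=0$ for every $C$ such that $H_{n+1}(Z_GC)$ is $p$-separable for all primes $p$ dividing $|C|$.
\end{enumerate}
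\end{maintechnical}

We do not prove Conjecture~\ref{conj}.
Outside the summands with $t=0$, our method says nothing about infinitely divisible homology classes, and we do not prove \assB.
Remark~\ref{limitation} explains both restrictions.

We end the introduction with earlier work.
The Farrell-Jones Conjecture is known by geometric methods for many groups, including hyperbolic groups, CAT(0)-groups, and mapping class groups; see \cite{RV} and \cite{BB}.
Corti\~nas and Tartaglia \cite{CT} deduce rational injectivity, with coefficients in $\Z$ and in number fields, from an isomorphism conjecture with coefficients in trace class operators.

Our treatment of $t\ge1$ uses the cyclotomic trace and the pullback square of \cite{BHM}.
The comparison with cyclotomic rings and the use of the Burnside ring are taken from \cite{LRRV}.
The description of $K_{-1}$ of finite groups by an arithmetic square goes back to Bass and Carter \cite{Carter}; see also \cite{Lehner} for groups satisfying the Farrell-Jones Conjecture.
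Frobenius arguments for Hattori-Stallings ranks are due to Bass \cite{Bass}, Linnell \cite{Linnell}, and Cliff \cite{Cliff}, and Proposition~\ref{Frobenius} is an analogue of these in higher degrees.
The recent proof of the Bass trace conjecture \cite{OAI} concerns elements of infinite order and is not used here.

\section{Discussion of the assumptions}\label{ASSUMPTIONS}

In this section we compute the spaces $N_{s,t}(C)$ under our assumptions.
We then deduce Theorems~\ref{main} and~\ref{classical} from Theorem~\ref{technical}.

Assumption \assAo{} ignores torsion.
It follows from \assA, and it holds whenever the homology groups are almost finitely generated in the sense of \cite{LRRV}.
It also holds for every group of type $FP_{d-1}$ and cohomological dimension $d$.
Such a group is torsion-free, and its top homology group is free abelian, though possibly of infinite rank.

\begin{lemma}\label{abelian}
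Let $H$ be an abelian group.
\begin{enumerate}
\item\label{i:separable} If every subgroup of finite rank of $H/\tors$ is finitely generated, then $H$ is $p$-separable for all $p$.
\item\label{i:reduced} If $H/\tors$ has no subgroup isomorphic to $\Z[\frac1p]$, then every non-zero element of $H_\Q$ is detected by a homomorphism $H\to\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $H$ is torsion-free.
If $A\le H$ is pure, then $H/A$ is torsion-free, and so $\Ext(H/A,\Z_p)=0$ because $\Z_p$ is a cotorsion group \cite[Chapter~IX]{Fuchs}.
Hence every homomorphism $A\to\Z_p$ extends to $H$.

\ref{i:separable} A non-zero element of $H\otimes\Q_p$ lies in $A\otimes\Q_p$ for a pure subgroup $A$ of finite rank.
This subgroup is free, so a homomorphism $A\to\Z$ detects the element.

\ref{i:reduced} Let $0\ne z\in H$ and let $A=H\cap\Q z$.
By assumption $z$ is not divisible in $A$ by all powers of $p$.
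Hence $A\otimes\Z_{(p)}\cong\Z_{(p)}$, and $A$ embeds in $\Z_p$.
\end{proof}

We turn to \assB.
For $t\ge1$, the map $K_t(\Z[C])\to K_t(\mathcal M_C)$ is a rational isomorphism \cite[proof of Lemma~16.1]{LRRV}.
By Borel's theorem, both groups are torsion when $t$ is even.
For $t\ge1$ define the $\Q[\Aut(C)]$-module
\[
D_t(C)=\{\,x\in\Theta K_t(C)\mid\lambda_p(x)=0\text{ for all $p$}\,\}.
\]
We use two facts from \cite[Propositions~2.4 and~2.9]{LRRV}.
First, for all $d$ and $p$ the map $K_1(\Z[\zeta_d])_\Q\to K_1(\Z_p\otimes\Z[\zeta_d];\Z_p)_\Q$ is injective.
Second, for all $t$ and all regular primes $p$, including $p=2$, the map
\begin{equation}\label{eq:regular}
K_t(\Z)_\Q\TO K_t(\Z_p;\Z_p)_\Q
\end{equation}
is injective.

\begin{proposition}\label{defect}
Let $C$ be a finite cyclic group and let $t\ge1$.
\begin{enumerate}
\item\label{i:D-low} If $t=1$ or $t$ is even, then $D_t(C)=0$.
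\item\label{i:D-B} If \assB{} holds in degree $t$ for all subgroups of $C$, then $D_t(C)=0$.
\item\label{i:D-invariant} The invariants $D_t(C)^{\Aut(C)}$ always vanish.
\end{enumerate}
\end{proposition}

\begin{proof}
Part~\ref{i:D-low} follows from the facts just recalled.
So let $t=2i-1\ge3$.

\ref{i:D-B} If $\mathcal O$ is the ring of integers in a finite extension $E$ of $\Q_p$, then the torsion subgroup of $K_t(\mathcal O;\Z_p)$ is cyclic of order $|H^0(E;\Q_p/\Z_p(i))|$ \cite[Theorem~VI.7.4]{Weibel}.
It is trivial if $E$ is unramified and $p>i+1$.
Thus $K_t(\Z_p\otimes\Z[\zeta_d];\Z_p)$ is torsion-free for almost all $p$.
An element of $K_t(\Z[\zeta_d])$ whose image is torsion for each $p$ therefore has torsion image in the product over all $p$.
By \assB{} it is torsion.

\ref{i:D-invariant} The group $\Aut(C)$ acts on the factor $\Z[\zeta_d]$ of $\mathcal M_C$ through the full Galois group.
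By rational Galois descent,
\begin{equation}\label{eq:invariants}
K_t(\Z[C])_\Q^{\Aut(C)}\cong\bigoplus_{d\mid c}K_t(\Z)_\Q\,.
\end{equation}
The map $K_t(\Z_p;\Z_p)_\Q\to K_t(\Z_p\otimes\Z[\zeta_d];\Z_p)_\Q$ is injective, because its composite with the transfer is multiplication by the degree of $\Q(\zeta_d)$.
Together with \eqref{eq:regular}, this shows that $\lambda_p$ is injective on \eqref{eq:invariants} when $p$ is regular.
\end{proof}

\begin{proposition}\label{N}
If $H_s(Z_GC)$ is $p$-separable for all $p$, then
\[
N_{s,t}(C)=\bigl(H_s(Z_GC)_\Q\otimes_\Q D_t(C)\bigr)^{W_GC}.
\]
\end{proposition}

\begin{proof}
The right-hand side is clearly contained in the left.
Let $y=\sum_jz_j\otimes x_j\in N_{s,t}(C)$, with the $z_j$ linearly independent over $\Q$, and fix $p$.
The $z_j$ are linearly independent over $\Q_p$ in $H_s(Z_GC)\otimes\Q_p$.
By $p$-separability, the vectors $(\varphi(z_j))_j$, as $\varphi$ varies, span the whole coordinate space over $\Q_p$.
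Since $\sum_j\varphi(z_j)\lambda_p(x_j)=0$ for all $\varphi$, we get $\lambda_p(x_j)=0$ for all $j$.
\end{proof}

So \assB{} matters only for those irreducible representations of $W_GC$ that occur in the homology of the centralizer.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{classical}]
Assume \assAo.
Then all the groups $H_s(Z_GC)$ are $p$-separable for all $p$, by Lemma~\ref{abelian}.
If $n\le2$, then only $t\le2$ occurs in \eqref{eq:mu}.
In this case, and for all $n$ under \assB, Propositions~\ref{defect} and~\ref{N} show that the spaces $N_{s,t}(C)$ with $s+t=n$ vanish.
The three parts of Theorem~\ref{technical} now give Theorem~\ref{main}.

For Theorem~\ref{classical}, apply Theorem~\ref{technical} to an element supported on $C=1$.
We have $K_{-1}(\Z)=0$, and $K_t(\Z)_\Q$ has dimension at most one.
Therefore $N_{s,t}(1)=0$ by \eqref{eq:regular} and Lemma~\ref{abelian}\ref{i:reduced}.
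\end{proof}

\section{Strategy of the proof and outline}\label{STRATEGY}

We prove Theorem~\ref{technical} in two steps.

\begin{theorem}[Detection Theorem]\label{detection}
Parts \ref{i:zero} and \ref{i:positive} of Theorem~\ref{technical} hold.
\end{theorem}

\begin{theorem}[Boundary Theorem]\label{boundary}
Part \ref{i:negative} of Theorem~\ref{technical} holds.
\end{theorem}

The first step rests on the following diagram.
Here $\bL(G)$ is the $p$-completed suspension of the $S^1$-homotopy orbits of the free loop space of $BG$, and the vertical maps come from the cyclotomic trace.
\[
\begin{tikzcd}
H_s(Z_GC)_\Q\otimes K_t(\Z[C])_\Q\arrow[r]\arrow[d]&K_{s+t}(\Z[G])_\Q\arrow[d]\\
H_s(Z_GC)_\Q\otimes\pi_t\bL(C)_\Q\arrow[r]&\pi_{s+t}\bL(G)_\Q\arrow[r,"\varepsilon"]&\Q_p
\end{tikzcd}
\]
In \cite{LRRV}, Assumption \assA{} is used to commute the source of the assembly map with the homotopy limit that defines $\bL$.
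We never form that source.
Instead we build functionals $\varepsilon$ on the target, one for each element of finite order and each suitable $\Z_p$-valued cohomology class of its centralizer.
This is done in Section~\ref{LOOPS}.
The resulting equations are triangular with respect to the order of $C$, and we solve them in Section~\ref{DETECTION}.

The summands with $t=-1$ map to zero in $\pi_*\bL(G)_\Q$, so the second step needs another argument.
We lift them along the boundary map of an arithmetic square to the groups $K_{n+1}(\Q_p[G])$ and apply the Dennis trace there.
The indeterminacy of the lift comes from $\Z[\frac1N][G]$ and from the rings $\Z_p[G]$.
The former contributes rational classes that do not depend on $p$.
In Section~\ref{FROBENIUS} we show that the latter contribute nothing at elements of order divisible by $p$.
Comparing the different primes proves the Boundary Theorem in Section~\ref{NEGATIVE}.
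The remaining applications are in Section~\ref{APPLICATIONS}.

\begin{remark}\label{limitation}
If $H_s(Z_GC)$ is divisible, then it has no non-zero homomorphism to $\Z_p$, and $N_{s,t}(C)=E_{s,t}(C)$.
This happens for $G=\Q$ and $s=1$, the example used in \cite[Section~3]{LRRV} to show that topological cyclic homology cannot prove Conjecture~\ref{conj}.
If $D_t(C)\ne0$, then its elements are invisible to all the maps $\lambda_p$ already for $G=C$.
We have no way around either difficulty.
\end{remark}

\section{Conventions}\label{CONVENTIONS}

\subsection{Pairings}\label{PAIRINGS}
Let $\mathbf F$ be a functor from groupoids to spectra that preserves equivalences.
For a finite cyclic subgroup $C\le G$, assembly and multiplication give maps
\[
(BZ_GC)_+\wedge\mathbf F(C)\TO\mathbf F(Z_GC\times C)\TO\mathbf F(G).
\]
Rational stable homotopy is rational homology, so we get a pairing
\[
H_s(Z_GC)_\Q\otimes\pi_t\mathbf F(C)_\Q\TO\pi_{s+t}\mathbf F(G)_\Q,\qquad z\otimes x\longmapsto z\cdot x.
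\]
It commutes with natural transformations in $\mathbf F$.
For the non-connective $K$-theory functor $\mathbf F=\K(\Z[-])$, its restriction to $E_{s,t}(C)$ is the map $\mu_{s+t}$ on that summand.
This is how the Chern character is constructed in \cite[Sections~4 and~5]{L-Chern}; compare \cite[Section~12]{LRRV}.

For $a\in G$ we write $a_*$ for the maps induced by $u\mapsto aua^{-1}$.
If $g\in G$ has finite order, we write $Z_Gg=Z_G\langle g\rangle$.
If $h\in C$ is conjugate to $g$, we choose $a_h\in G$ with $a_hha_h^{-1}=g$.
The induced map $a_{h*}\colon H_s(Z_GC)\to H_s(Z_Gg)$ does not depend on the choice.

\subsection{The Burnside ring}\label{BURNSIDE}
Let $R$ be a ring or a ring spectrum.
The Burnside ring of $C$ acts on the $K$-theory and the topological cyclic homology of $R[C]$, with $C/D$ acting by restriction to $D$ followed by induction.
These operations come from exact functors.
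So they commute with trace maps, with change of coefficients, and with the boundary maps of localization sequences.
The idempotent $\Theta_C$ annihilates all elements induced from proper subgroups, and the image of $1-\Theta_C$ is spanned by such elements.

\subsection{Linearization and the Dennis trace}\label{DENNIS}
A map of connective ring spectra that is an isomorphism on $\pi_0$ and a rational equivalence induces a rational equivalence on non-connective $K$-theory; see \cite[Proposition~2.2]{Waldhausen} and, for non-positive degrees, \cite[Theorem~9.53]{BGT}.
We apply this to $\Sph[G]\to\Z[G]$ and to $\Sph_p[G]\to\Z_p[G]$, where $\Sph_p$ is the $p$-completed sphere spectrum.

The free loop space $LBG$ has one component $L_g$ for each conjugacy class $[g]$.
Evaluation at the base point identifies $L_g$ with the classifying space of the centralizer of $g$.
For a commutative ring $R$, the Dennis trace over $R$ is a map
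\[
\tr=(\tr_g)\colon K_m(R[G])\TO H_m(LBG;R)=\bigoplus_{[g]}H_m(L_g;R).
\]
It comes from a map of spectra that is natural in $R$ and in the groupoid.
Its target is a direct sum, so each element has only finitely many non-zero components.

\subsection{Topological cyclic homology}\label{TCSECTION}
Fix a prime $p$, which we omit from the notation, and let $\T$ be the circle group.
For a group or groupoid $G$, let $\TC(G)$ be the $p$-completed topological cyclic homology of $\Sph[G]$, and put
\[
\bT(G)=(\Sigma^\infty_+LBG)^\wedge_p,\qquad\bL(G)=\bigl(\Sigma\,\Sigma^\infty_+(LBG)_{h\T}\bigr)^\wedge_p.
\]
The spectrum $\bT(G)$ is the $p$-completion of $\THH(\Sph[G])$.
The cyclotomic trace $\K(\Sph[G])\to\TC(G)$ is a natural transformation defined on non-connective $K$-theory \cite{BGT}.
There is a homotopy cartesian square
\begin{equation}\label{eq:BHM}
\begin{tikzcd}
\TC(G)\arrow[r,"\alpha"]\arrow[d]&\bL(G)\arrow[d,"\trf"]\\
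\bT(G)\arrow[r,"1-\Delta_p"]&\bT(G)
\end{tikzcd}
\end{equation}
in which $\alpha$ is natural in $G$, $\trf$ is the circle transfer, and $\Delta_p$ is induced by the map that traverses a loop $p$ times.
See \cite[Theorem~5.17]{BHM}, \cite[Section~IV.3]{NS}, and \cite[Section~11]{LRRV}.

We use two formal properties of $p$-completion.
Maps between $p$-complete spectra are $\Z_p$-linear on homotopy groups.
A class in $H^m(X;\Z_p)$ extends uniquely to a map $(\Sigma^\infty_+X)^\wedge_p\to\Sigma^mH\Z_p$.

\section{Cohomology classes on free loop spaces}\label{LOOPS}

Let $g\in G$ have finite order and put $\overline Z_g=Z_Gg/\langle g\rangle$.
The $\T$-orbit of a point of $L_g$ represents $g$ in $\pi_1L_g=Z_Gg$.
Hence $(L_g)_{h\T}$ has fundamental group $\overline Z_g$, and there is a map
\[
q_g\colon(L_g)_{h\T}\TO B\overline Z_g
\]
whose restriction to $L_g$ is induced by the projection $Z_Gg\to\overline Z_g$.
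We call a homomorphism $\varphi\colon H_s(Z_Gg)\to\Z_p$ \emph{equivariant} if it is evaluation on the pullback of a class $\psi\in H^s(B\overline Z_g;\Z_p)$.

\begin{lemma}\label{equivariant}
Every homomorphism $\varphi\colon H_s(Z_Gg)\to\Z_p$ has a positive integer multiple that is equivariant.
\end{lemma}

\begin{proof}
Let $c$ be the order of $g$.
In the homology spectral sequence of the extension $\langle g\rangle\to Z_Gg\to\overline Z_g$, all rows but the bottom one are annihilated by $c$.
So the kernel and the cokernel of $H_s(Z_Gg)\to H_s(\overline Z_g)$ are annihilated by $c^s$.
Since $\Z_p$ is torsion-free, $\varphi$ vanishes on the kernel.
For $v\in H_s(\overline Z_g)$ put $\overline\varphi(v)=\varphi(w)$, where $w$ is any preimage of $c^sv$.
Then $\overline\varphi$ pulls back to $c^s\varphi$, and it comes from a cohomology class by the universal coefficient theorem.
\end{proof}

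Fix an equivariant $\varphi$, a class $\psi$ inducing it, and an integer $j\ge0$.
Let $e\in H^2(B\T;\Z)$ be the standard generator.
Extend $q_g^*\psi\cup e^j$ by zero to the other components of $(LBG)_{h\T}$.
The resulting class of degree $s+2j$ defines a homomorphism
\[
\varepsilon=\varepsilon_{g,\psi,j}\colon\pi_{s+2j+1}\bL(G)_\Q\TO\Q_p.
\]

To compute it, consider first a finite cyclic group $C$.
For $h\in C$ write $L^C_h\simeq BC$ for the corresponding component of $LBC$.
The space $(L^C_h)_{h\T}$ is of finite type, and its projection to $B\T$ is a rational homology equivalence.
Let $[h]_i\in H_{2i}((L^C_h)_{h\T};\Q)$ be the class that maps to the dual of $e^i$.
These classes give identifications
\begin{equation}\label{eq:finite}
\pi_t\bL(C)_\Q=
\begin{cases}
\Q_p[C]&\text{if $t=2i+1\ge1$,}\\
0&\text{otherwise,}
\end{cases}
\end{equation}
which are natural for injective homomorphisms of cyclic groups.
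We write $x(h)$ for the coefficient of $h$ in $x\in\Q_p[C]$.

\begin{proposition}\label{evaluation}
Let $C\le G$ be finite cyclic, let $z\in H_{s'}(Z_GC)_\Q$, and let $x\in\pi_t\bL(C)_\Q$, where $s'+t=s+2j+1$.
If $s'\ne s$, then $\varepsilon(z\cdot x)=0$.
If $s'=s$, then, up to a sign that depends only on $s$,
\[
\varepsilon(z\cdot x)=\sum_{h\in C\cap[g]}\varphi(a_{h*}z)\,x(h).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:finite} we may assume that $t=2i+1\ge1$.
Both sides are $\Q_p$-linear in $x$, so we may also assume that $x=[h]_i$.
This class exists before $p$-completion.
There the pairing is induced by the map
\[
BZ_GC\times(L^C_h)_{h\T}\TO(LBG)_{h\T}
\]
that multiplies a loop in $BC$ by a constant loop in $BZ_GC$.
This is a map over $B\T$, and it lands in the component of $h$.
So $\varepsilon(z\cdot x)=0$ unless $h\in[g]$.

Suppose that $h\in[g]$.
The composite with $q_g$ has an aspherical target.
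It is therefore determined by its effect on fundamental groups, which is
\[
Z_GC\times C/\langle h\rangle\TO\overline Z_g,\qquad(u,v)\longmapsto a_huva_h^{-1}.
\]
It follows that the map to $B\overline Z_g\times B\T$ factors through $BZ_GC\times B(C/\langle h\rangle)\times B\T$.
The middle factor is rationally acyclic.
So $z\times[h]_i$ maps to the cross product of the image of $a_{h*}z$ in $H_{s'}(\overline Z_g)_\Q$ with the dual of $e^i$.
The class $\psi\times e^j$ takes the value $\varphi(a_{h*}z)$ on this product if $i=j$, and the value $0$ otherwise.
\end{proof}

\section{Proof of the Detection Theorem}\label{DETECTION}

Let $C$ be finite cyclic and let $t\ge1$ be odd.
Since $\pi_m\bT(C)_\Q=0$ for $m\ge1$, the square \eqref{eq:BHM} shows that
\begin{equation}\label{eq:alpha}
\alpha\colon\pi_t\TC(C)_\Q\TO\pi_t\bL(C)_\Q=\Q_p[C]
\end{equation}
is an isomorphism.
The inverse of linearization, the cyclotomic trace, and $\alpha$ compose to an $\Aut(C)$-equivariant map
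\[
\rho_p\colon K_t(\Z[C])_\Q\TO\Q_p[C].
\]

\begin{lemma}\label{rho}
\leavevmode
\begin{enumerate}
\item\label{i:factor} The map $\lambda_p$ is the composite of $\rho_p$ with a $\Q_p$-linear map.
\item\label{i:generators} Let $v$ lie in the $\Q_p$-span of $\rho_p(\Theta K_t(C))$.
If $v(g)=0$ for all generators $g$ of $C$, then $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{i:factor} The $\Z_p$-algebra $\Z_p\otimes\mathcal M_C$ is finitely generated as a module.
By a theorem of Hesselholt and Madsen \cite{HM}, its $p$-completed cyclotomic trace is an isomorphism in degrees $\ge0$.
Now use naturality of the trace for $\Sph[C]\to\Z_p\otimes\mathcal M_C$ and the isomorphism \eqref{eq:alpha}.

\ref{i:generators} Regard $v$ as an element of $\pi_t\TC(C)_\Q$.
The idempotent $\Theta_C$ acts $\Q_p$-linearly on this group and commutes with the trace, so $\Theta_Cv=v$.
By assumption $v$ lies in the sum of the subspaces $\Q_p[D]$ for proper subgroups $D<C$.
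Since \eqref{eq:alpha} is a natural isomorphism, $v$ is a sum of elements induced from proper subgroups.
Hence $\Theta_Cv=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detection}]
Let $y\in\ker\mu_n$.

We begin with $t=0$.
The Dennis trace, followed by evaluation of loops at the base point, is a natural transformation $\K(\Z[-])\to H\Z\wedge B(-)_+$.
Since $H_t(C)_\Q=0$ for $t\ne0$, the induced map $K_n(\Z[G])_\Q\to H_n(G)_\Q$ annihilates the images of all summands with $t\ne0$.
By Swan's theorem, $K_0(\Z[C])_\Q$ is spanned by the free module, so $\Theta K_0(C)=0$ for $C\ne1$.
On $E_{n,0}(1)=H_n(G)_\Q$ the composite with $\mu_n$ is the identity.
Thus $y_{n,0}(1)=0$, which proves part~\ref{i:zero}.

For part~\ref{i:positive} we may assume that $t=2j+1$, since $E_{s,t}(C)=0$ for even $t\ge2$.
Fix $s$ and $t$ with $s+t=n$, fix a prime $p$, and write $y_C=y_{s,t}(C)$.
By Lemma~\ref{rho}\ref{i:factor} it suffices to prove that
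\begin{equation}\label{eq:claim}
(\varphi\otimes\rho_p)(y_C)=0\quad\text{for all $C$ and all $\varphi\in\Hom(H_s(Z_GC),\Z_p)$}.
\end{equation}
Only finitely many $y_C$ are non-zero.
So if \eqref{eq:claim} fails, we can choose a counterexample $C$, $\varphi$ with $|C|$ maximal.
By Lemma~\ref{rho}\ref{i:generators}, there is a generator $g$ of $C$ with $(\varphi\otimes\rho_p)(y_C)(g)\ne0$.
By Lemma~\ref{equivariant}, we may assume that $\varphi$ is equivariant, induced by a class $\psi$.

Map $\mu_n(y)=0$ to $\pi_n\bL(G)_\Q$ and apply $\varepsilon_{g,\psi,j}$.
All maps involved commute with the pairings.
By Proposition~\ref{evaluation}, only the components of bidegree $(s,t)$ contribute, and we obtain
\begin{equation}\label{eq:triangular}
0=\sum_{(C')}\ \sum_{h\in C'\cap[g]}\bigl((\varphi\circ a_{h*})\otimes\rho_p\bigr)(y_{C'})(h).
\end{equation}
The terms with $|C'|>|C|$ vanish by maximality, because $\varphi\circ a_{h*}$ is a homomorphism $H_s(Z_GC')\to\Z_p$.
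If $|C'|\le|C|$ and $C'$ contains a conjugate of $g$, then $C'$ is conjugate to $C$, and so $C'=C$.
The set $C\cap[g]$ is a free orbit of $W_GC$, and the corresponding elements $a_h$ normalize $C$.
Since $\rho_p$ is equivariant and $y_C$ is invariant, each of these terms equals $(\varphi\otimes\rho_p)(y_C)(g)$.
So \eqref{eq:triangular} reads
\[
0=|W_GC|\cdot(\varphi\otimes\rho_p)(y_C)(g),
\]
a contradiction.
\end{proof}

\section{The Frobenius and \texorpdfstring{$p$}{p}-singular elements}\label{FROBENIUS}

An element is \emph{$p$-singular} if its order is finite and divisible by $p$.
For a finite group $G$, the character of a projective $\Z_p[G]$-module vanishes on such elements.
We need a version of this fact for all groups and all degrees.
Recall that $H_m(L_g;\Z_p)=H_m(Z_Gg)\otimes\Z_p$.

\begin{proposition}\label{Frobenius}
Let $G$ be any group, let $m\ge0$, and let $b\in K_m(\Z_p[G])$.
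If $g\in G$ is $p$-singular, then $\varphi(\tr_gb)=0$ for every homomorphism $\varphi\colon H_m(Z_Gg)\to\Z_p$, extended $\Z_p$-linearly.
In particular, if $H_m(Z_Gg)$ is $p$-separable, then $\tr_gb$ vanishes in $H_m(Z_Gg)\otimes\Q_p$.
\end{proposition}

\begin{proof}
After replacing $b$ by a positive multiple, we may lift it to $K_m(\Sph_p[G])$.
The map $\THH(\Sph[G])\to\THH(\Sph_p[G])$ is an equivalence after $p$-completion, and hence so is the map on topological cyclic homology.
Thus the lift determines an element of $\pi_m\TC(G)$.
Let $\tau\in\pi_m\bT(G)$ and $\sigma\in\pi_m\bL(G)$ be its images in \eqref{eq:BHM}, so that
\begin{equation}\label{eq:tau}
\tau-\Delta_p\tau=\trf\sigma.
\end{equation}

For every class $\xi\in H^m(LBG;\Z_p)$ we have
\begin{equation}\label{eq:same}
\langle\xi,\tau\rangle=\langle\xi,\tr b\rangle.
\end{equation}
Indeed, the two sides are computed by two maps $\THH(\Sph_p[G])\to\Sigma^mH\Z_p$.
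One factors through $\bT(G)$, and the other through $H\Z_p\wedge LBG_+$.
Both restrict to $\xi$ on $\THH(\Sph[G])=\Sigma^\infty_+LBG$.
Since the target is $p$-complete, they are homotopic.

Suppose that the proposition fails for $b$.
Only finitely many components of $\tr b$ are non-zero, so we can choose a counterexample $g$, $\varphi$ with $g$ of maximal order.
By Lemma~\ref{equivariant}, we may assume that $\varphi$ is induced by a class $\psi$ on $B\overline Z_g$.
Extend $q_g^*\psi$ by zero to a class $\overline\xi$ on $(LBG)_{h\T}$.
Let $\xi=\pi^*\overline\xi$, where $\pi\colon LBG\to(LBG)_{h\T}$ is the projection.

In cohomology, the circle transfer induces integration along the fibers of $\pi$, up to sign.
Since $\pi_!\pi^*\overline\xi=\overline\xi\cup\pi_!(1)=0$, we get $\langle\xi,\trf\sigma\rangle=0$.
Now \eqref{eq:tau} and \eqref{eq:same} give
\[
\varphi(\tr_gb)=\langle\xi,\tr b\rangle=\langle\Delta_p^*\xi,\tr b\rangle.
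\]
The map $\Delta_p$ sends $L_h$ to $L_{h^p}$.
So $\Delta_p^*\xi$ is supported on the components $L_h$ with $h^p\in[g]$.
The right-hand side is therefore a finite sum of terms $\varphi_h(\tr_hb)$, where $h^p\in[g]$ and $\varphi_h\in\Hom(H_m(Z_Gh),\Z_p)$.
Because $p$ divides the order of $g$, the order of every such $h$ is $p$ times the order of $g$.
All these terms vanish by maximality.
Hence $\varphi(\tr_gb)=0$, a contradiction.
\end{proof}

\section{Proof of the Boundary Theorem}\label{NEGATIVE}

Let $S$ be a finite set of primes and let $N$ be their product.
The square of spectra
\[
\begin{tikzcd}
\K(\Z[G])\arrow[r]\arrow[d]&\K(\Z[\tfrac1N][G])\arrow[d]\\
\prod_{p\in S}\K(\Z_p[G])\arrow[r]&\prod_{p\in S}\K(\Q_p[G])
\end{tikzcd}
\]
is homotopy cartesian and natural in the groupoid $G$.
Indeed, by the localization theorem, the horizontal fibers are the $K$-theory spectra of the perfect complexes that become acyclic on inverting $N$.
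These two categories are equivalent, since $\Z[G]\to\prod_{p\in S}\Z_p[G]$ is flat and is an isomorphism modulo all powers of $N$; compare \cite[Section~V.7]{Weibel}.
We get exact sequences
\begin{equation}\label{eq:MV}
K_m(\Z[\tfrac1N][G])\oplus\bigoplus_{p\in S}K_m(\Z_p[G])\TO\bigoplus_{p\in S}K_m(\Q_p[G])\xrightarrow{\ \partial\ }K_{m-1}(\Z[G]).
\end{equation}
Since $\partial$ comes from a natural transformation, it commutes with the pairings of Subsection~\ref{PAIRINGS}, up to a sign that depends only on the homological degree.

Let $C$ be a finite cyclic group whose order $c$ has all its prime divisors in $S$.
Put $R_p(C)=\Theta_C(K_0(\Q_p[C])_\Q)$.
The trivial module $\Z[\frac1N]$ is projective over $\Z[\frac1N][C]$, and we set
\[
\theta=c\cdot\Theta_C[\Z[\tfrac1N]]\in K_0(\Z[\tfrac1N][C])_\Q\,.
\]
We write $\theta_p\in R_p(C)$ for its image.

\begin{lemma}\label{finite}
\leavevmode
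\begin{enumerate}
\item\label{i:onto} The map $\partial\colon\bigoplus_{p\mid c}R_p(C)\to\Theta K_{-1}(C)$ is surjective and annihilates the element $(\theta_p)_{p\mid c}$.
\item\label{i:character} For $h\in C$, the map $\tr_h\colon R_p(C)\to\Q_p$ is zero if $h$ does not generate $C$.
If $h$ generates $C$, then it is injective and sends $\theta_p$ to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{i:onto} The ring $\Z[\frac1N][C]$ is regular, and $K_{-1}(\Z_p[C])=0$ \cite{Carter}.
So $\partial$ is surjective in \eqref{eq:MV} for $G=C$ and $m=0$, and it remains so after applying $\Theta_C$.
If $p\nmid c$, then $\Z_p[C]$ is a maximal order and $K_0(\Z_p[C])\to K_0(\Q_p[C])$ is surjective.
Hence $\partial$ vanishes on the summands with $p\nmid c$.
It also vanishes on $(\theta_p)_{p\in S}$, which comes from $\theta$.

\ref{i:character} If $x\in K_0(\Q_p[C])_\Q$ has character $\chi$, then $\tr_hx=\chi(h^{-1})/c$.
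The idempotent $\Theta_C$ multiplies characters by the indicator function of the set of generators.
This gives the first claim and the value of $\tr_h\theta_p$.
The values of $\chi$ lie in the subfield $\Q(\zeta_c)$ of an algebraic closure of $\Q_p$, and its values on the generators of $C$ are Galois conjugate over $\Q$.
So if $x\in R_p(C)$ and $\chi$ vanishes on one generator, then $\chi=0$, and hence $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{boundary}]
Put $m=n+1$.
We may assume that $m\ge0$.
By the hypothesis and by Theorem~\ref{detection}, the only non-zero components of $y$ are among the $y_C=y_{m,-1}(C)$.
Let $\mathcal C$ be the finite set of those $C$ with $y_C\ne0$, and let $S$ be the set of primes that divide the order of some $C\in\mathcal C$.

By Lemma~\ref{finite}\ref{i:onto} and averaging over $W_GC$, for each $C\in\mathcal C$ there are elements
\[
w_{C,p}\in\bigl(H_m(Z_GC)_\Q\otimes_\Q R_p(C)\bigr)^{W_GC}
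\qquad\text{with}\qquad
y_C=\sum_{p\in S}(\id\otimes\partial)(w_{C,p}),
\]
where $w_{C,p}=0$ if $p\nmid|C|$.
Let $w_p\in K_m(\Q_p[G])_\Q$ be the image of $\sum_Cw_{C,p}$ under the pairing.
Then $\partial((w_p)_p)=\pm\mu_n(y)=0$.
By \eqref{eq:MV}, there are $u\in K_m(\Z[\frac1N][G])_\Q$ and $b_p\in K_m(\Z_p[G])_\Q$ whose images satisfy
\begin{equation}\label{eq:w}
w_p=u+b_p\qquad\text{for all $p\in S$.}
\end{equation}

Suppose that $C\in\mathcal C$ is such that $H_m(Z_GC)$ is $p$-separable for all $p$ dividing $c=|C|$.
Let $g$ be a generator of $C$ and let $p\mid c$.
We apply $\tr_g$ to \eqref{eq:w}, with values in $H_m(Z_GC)\otimes\Q_p$.

On the left, the Dennis trace commutes with the pairing, and so
\[
\tr_gw_p=\sum_{C'\in\mathcal C}\ \sum_{h\in C'\cap[g]}(a_{h*}\otimes\tr_h)(w_{C',p}).
\]
By Lemma~\ref{finite}\ref{i:character}, a term can be non-zero only if $h$ generates $C'$, and this forces $C'=C$.
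Since $w_{C,p}$ is invariant, we get
\[
\tr_gw_p=|W_GC|\cdot(\id\otimes\tr_g)(w_{C,p}).
\]

On the right, $\tr_gb_p=0$ by Proposition~\ref{Frobenius}, because $g$ is $p$-singular.
The class $z=|W_GC|^{-1}\tr_gu$ lies in $H_m(Z_GC)_\Q$ and does not depend on $p$.
Therefore
\[
(\id\otimes\tr_g)(w_{C,p})=z\otimes1=(\id\otimes\tr_g)(z\otimes\theta_p).
\]
The map $\id\otimes\tr_g$ is injective by Lemma~\ref{finite}\ref{i:character}.
So $w_{C,p}=z\otimes\theta_p$ for all $p\mid c$.
Lemma~\ref{finite}\ref{i:onto} now gives $y_C=z\otimes\partial((\theta_p)_{p\mid c})=0$, contrary to $C\in\mathcal C$.
\end{proof}

This completes the proof of Theorem~\ref{technical}.

\section{Whitehead groups and Thompson's group \texorpdfstring{$V$}{V}}\label{APPLICATIONS}

We first treat the summands with $s=0$.
Since $H_0(Z_GC)=\Z$ is $p$-separable for all $p$, they require no assumption on the homology of $G$.
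On these summands $\mu_n$ factors as
\begin{equation}\label{eq:colim}
\bigoplus_{(C)}E_{0,n}(C)\TO\colim_{H\in\SubG}K_n(\Z[H])_\Q\TO K_n(\Z[G])_\Q\,.
\end{equation}
The first map is surjective.
Indeed, by Artin induction $K_n(\Z[H])_\Q$ is spanned by elements induced from cyclic subgroups.
By Subsection~\ref{BURNSIDE} and induction on the order, it is then spanned by elements induced from the spaces $\Theta K_n(C)$.
Finally, conjugate elements have the same image in the colimit.

\begin{proof}[Proof of Theorem~\ref{Whitehead}]
For $n=-1$, the composite \eqref{eq:colim} is all of $\mu_{-1}$.
It is injective by Theorem~\ref{technical}\ref{i:negative}, and hence so is the second map in \eqref{eq:colim}.

Now let $n=1$.
For finite $H$ we have $\Wh(H)_\Q=K_1(\Z[H])_\Q$.
For arbitrary $G$, the group $\Wh(G)_\Q$ is the quotient of $K_1(\Z[G])_\Q$ by the image of $E_{1,0}(1)=H_1(G)_\Q$.
Take an element of the colimit that vanishes in $\Wh(G)_\Q$, and lift it to $x\in\bigoplus_{(C)}E_{0,1}(C)$.
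There is a $z\in E_{1,0}(1)$ such that $x-z\in\ker\mu_1$.
By Theorem~\ref{technical}\ref{i:positive}, the components of $x$ lie in the spaces $N_{0,1}(C)$.
These vanish by Propositions~\ref{defect}\ref{i:D-low} and~\ref{N}.
So $x=0$.
\end{proof}

\begin{addendum}
Let $G$ be a group that satisfies \assB, or one in which $W_GC=\Aut(C)$ for all finite cyclic subgroups $C$.
Then the second map in \eqref{eq:colim} is injective for all $n\in\Z$.
\end{addendum}

\begin{proof}
In either case, $N_{0,n}(C)=D_n(C)^{W_GC}$ vanishes for $n\ge1$, by Propositions~\ref{defect} and~\ref{N}.
So the composite \eqref{eq:colim} is injective by Theorem~\ref{technical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{V}]
Under the stated assumptions, Propositions~\ref{defect}\ref{i:D-invariant} and~\ref{N} give
\[
N_{s,t}(C)=H_s(Z_GC)_\Q\otimes D_t(C)^{\Aut(C)}=0.
\]
So $\mu_n$ is injective by Theorem~\ref{technical} and Lemma~\ref{abelian}\ref{i:separable}.

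We verify the assumptions for $V$.
An element $g\in V$ of finite order is represented by a pair of equal trees \cite[Section~6]{BCST}.
It therefore lies in a finite symmetric subgroup of $V$, in which it is conjugate to every generator of $C=\langle g\rangle$.
So $W_VC=\Aut(C)$.
By \cite[Theorem~1.1]{Bleak}, the centralizer $Z_VC$ is a finite product of groups $K\rtimes G_{2,r}$, where $K$ is locally finite and the Higman-Thompson group $G_{2,r}$ is isomorphic to $V$.
Since $V$ is acyclic \cite[Theorem~6.4]{SW}, we get $H_s(Z_VC)_\Q=0$ for $s>0$.
Thus \assAo{} holds, and the Weyl groups act trivially on rational homology.

The group $V$ has cyclic subgroups of every finite order.
It remains to find, for $t=-1$ and for $t=4k+1\ge5$, infinitely many orders with $\Theta K_t(C)^{\Aut(C)}\ne0$.
For $t=4k+1\ge5$, take $C$ of prime order.
Then \eqref{eq:invariants} has dimension two, while the image of $1-\Theta_C$ is induced from $K_t(\Z)_\Q\cong\Q$.

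For $t=-1$, take $C$ of order $2\ell$ with $\ell$ an odd prime, and let $S=\{2,\ell\}$.
The element $\partial(\theta_2,0)$ is invariant.
If it were zero, then \eqref{eq:MV} would give $\theta_2=u+b_2$ and $0=u+b_\ell$, with $u$ and $b_p$ as in \eqref{eq:w}.
Applying $\tr_g$ for a generator $g$ and using Proposition~\ref{Frobenius}, we would get both $\tr_gu=1$ and $\tr_gu=0$.
So $\partial(\theta_2,0)\ne0$.
\end{proof}

\end{document}
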